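\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Singular solutions of the constant $Q$-curvature equation of higher and fractional order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the positive solutions of $(-\Delta)^\gamma u=u^{\frac{n+2\gamma}{n-2\gamma}}$ in $\R^n\setminus\{0\}$, where $\gamma<n/2$ is any positive integer or any real number in $(0,3]$. The singular solutions are of Delaunay type, and up to dilation there is exactly one for each admissible value of the Pohozaev invariant. As an application, we extend the Caffarelli--Gidas--Spruck theorem on isolated singularities to GJMS operators of every order less than $n$ and to the fractional Yamabe equation. The proofs rest on the factorization of the operator on the cylinder.

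\medskip
\noindent{\bf 2020 MSC:} Primary 53C18, 35J30, 35R11; Secondary 34C25, 35B40.
\end{abstract}

\section{Introduction}

The constant $Q$-curvature problem of order six and higher is now much better understood on closed manifolds. See \cite{gkw} for compactness, and \cite{lw}, following \cite{vetois}, for uniqueness on Einstein manifolds. A basic obstacle is the failure of the maximum principle (cf.\ \cite{glw}). On Einstein manifolds, Chen--Hou \cite{ch} avoided it by factorizing the sixth order GJMS operator and applying the maximum principle to one factor at a time. We use a similar factorization in a different problem, the classification of singular solutions.

Let $n\ge2$ and $0<\gamma<n/2$, and put
$$\mu=\frac{n-2\gamma}{2},\qquad \nu=\frac{n+2\gamma}{2},\qquad p=\frac{\nu}{\mu}.$$
Conformal metrics of constant positive $Q$-curvature of order $2\gamma$ on the twice punctured sphere correspond to solutions of
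\begin{equation}\label{pde}
(-\Delta)^\gamma u=u^p,\quad u>0\quad\hbox{in }\R^n\setminus\{0\}.
\end{equation}
By a \emph{solution} we mean a positive continuous function on $\R^n\setminus\{0\}$ with
\begin{equation}\label{int}
u(x)=I(u^p)(x):=c_{n,\gamma}\int_{\R^n}\frac{u(y)^p}{|x-y|^{2\mu}}\,dy,
\end{equation}
where $I$ is the Riesz potential of order $2\gamma$. For integer $\gamma$, every classical solution of \eqref{pde} satisfies \eqref{int} (Lemma \ref{reduction}). For the nonlocal case, see \cite{aghw}. By \cite{clo,li}, a solution which is bounded near the origin is a \emph{bubble} $C\big(\lambda/(\lambda^2+|x-x_0|^2)\big)^\mu$. The other solutions are called \emph{singular}.

For a radial function $u=|x|^{-\mu}v(-\log|x|)$, equation \eqref{int} reads
\begin{equation}\label{cyl}
v=G*v^p\ \hbox{ on }\R,\qquad G(t)=c_{n,\gamma}\int_{S^{n-1}}(2\cosh t-2\theta_1)^{-\mu}\,d\theta .
\end{equation}
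The formula for $(-\Delta)^\gamma|x|^{-a}$ gives $\int G(t)e^{-zt}dt=1/\Theta(z)$ for $|{\rm Re}\,z|<\mu$, where
\begin{equation}\label{theta}
\Theta(z)=4^\gamma\frac{\Gamma(\frac{\nu+z}2)\Gamma(\frac{\nu-z}2)}{\Gamma(\frac{\mu+z}2)\Gamma(\frac{\mu-z}2)}
=\Theta(0)\prod_{j=0}^\infty\frac{1-z^2/(\mu+2j)^2}{1-z^2/(\nu+2j)^2}.
\end{equation}
When $\gamma=k$ is an integer, the product telescopes. Then $G$ is the Green's function of
\begin{equation}\label{fact}
L=\prod_{j=0}^{k-1}\big(-\partial_t^2+(\mu+2j)^2\big),
\end{equation}
the GJMS operator of $\R\times S^{n-1}$ acting on functions of $t$. Set
$$\cB[f,g](t)=\iint_{x<t<y}G'(y-x)f(x)g(y)\,dx\,dy,\qquad H_t[v]=\frac{v(t)^{p+1}}{p+1}+\cB[v^p,v^p](t).$$
Along a solution of \eqref{cyl}, $H_t[v]$ is a constant $H(v)$, the Pohozaev invariant. The positive constant solution is $a_0=\Theta(0)^{1/(p-1)}$, and
$$h_0:=H(a_0)=-\frac{p-1}{2(p+1)}a_0^{p+1}.$$
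Let $\omega_0>0$ be defined by $\Theta(i\omega_0)=p\,\Theta(0)$.

The singular solutions were classified by Caffarelli--Gidas--Spruck \cite{cgs} for $\gamma=1$ and by Frank--K\"onig \cite{fk} for $\gamma=2$. The case $\gamma=3$ is treated by Andrade--Wei \cite{aw}. For general $\gamma$, singular solutions are radial \cite{clo2}, and periodic solutions of \eqref{cyl} were constructed in \cite{ddgw,jx}. A classification for $\gamma$ close to $1$ is given in \cite{adorw}. To our knowledge, the problem has remained open for all integers $\gamma\ge4$ and for all other fractional orders, including $\gamma=1/2$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$ and $0<\gamma<n/2$, and suppose that $\gamma\in\mathbb N$ or $\gamma\le3$. For every $h\in[h_0,0)$, equation \eqref{cyl} has exactly one positive solution $v_h$ with $H(v_h)=h$, up to translation. The singular solutions of \eqref{pde} are precisely
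$$u(x)=|x|^{-\mu}v_h(\tau-\log|x|),\qquad h\in[h_0,0),\ \tau\in\R .$$
Moreover:
\begin{enumerate}
\item[(a)] $v_{h_0}\equiv a_0$. For $h>h_0$, the function $v_h$ is periodic, with minimal period $T_h$. After a translation, it is even and strictly decreasing on $[0,T_h/2]$.
\item[(b)] $T_h$ is a $C^1$ function of $h$. It tends to $2\pi/\omega_0$ as $h\to h_0$ and to $\infty$ as $h\to0$.
\item[(c)] If $\gamma\in\mathbb N$, then $h\mapsto\min v_h$ is a decreasing bijection onto $(0,a_0]$.
\end{enumerate}
\end{theorem}

These solutions also describe isolated singularities. Let $\bar u(r)$ denote the mean of $u$ over $\partial B_r$.

\begin{theorem}\label{local}
Let $n,\gamma$ be as above and let $u$ be a positive continuous function on $B_1\setminus\{0\}$. Suppose that near the origin $u-I(1_{B_{1/2}}u^p)$ is bounded and
\begin{equation}\label{known}
C^{-1}\le|x|^\mu u(x)\le C,\qquad u(x)=\bar u(|x|)\big(1+O(|x|)\big).
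\end{equation}
Then there exist $h\in[h_0,0)$, $\tau\in\R$ and $\alpha>0$ such that
\begin{equation}\label{asym}
u(x)=|x|^{-\mu}v_h(\tau-\log|x|)\big(1+O(|x|^\alpha)\big)\quad\hbox{as }x\to0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $u>0$ solve $(-\Delta)^\gamma u=u^p$ in $B_1\setminus\{0\}$ with a non-removable singularity at $0$. Then \eqref{asym} holds in each of the following cases:
\begin{enumerate}
\item[(a)] $\gamma=k\in\mathbb N$, $u\in C^{2k}(B_1\setminus\{0\})$, and $(-\Delta)^ju\ge0$ for $1\le j<k$;
\item[(b)] $0<\gamma<1$, $u\in C^2(B_1\setminus\{0\})$, $u\ge0$ in $\R^n$, and $(1+|x|)^{-n-2\gamma}u\in L^1(\R^n)$.
\end{enumerate}
\end{corollary}

We remark that non-integer $\gamma>3$ is not covered. The restriction enters only through Lemma \ref{phase}. We also do not prove that $T_h$ is monotone.

For integer $\gamma$, we count sign changes along the factors of \eqref{fact}. This count is the discrete Lyapunov function of Mallet-Paret--Smith \cite{mps}. We combine it with the symplectic structure to reach, in every order, the phase plane picture found in order four by van den Berg \cite{vdb} and used in \cite{fk}. For fractional $\gamma$, we estimate the argument of \eqref{theta} factor by factor. This gives a frequency inequality of Popov type \cite{popov}. Inequalities of this kind were used by R.~A.~Smith \cite{smith} to reduce differential equations to the plane. The radial monotonicity of the potential plays a role similar to the one it has in \cite{fls}.

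The paper is organized as follows. In Section \ref{sec2} we expand the Green's function $G$ and state the key Proposition \ref{key}. It is proved in Section \ref{sec3} for integer $\gamma$ and in Section \ref{sec4} for $\gamma\le3$. The main results are deduced in Section \ref{sec5}. The computation of the argument of $\Theta$ is given in Appendix \ref{app}.

\section{Green's function and solutions on the cylinder}\label{sec2}

By \eqref{cyl}, $G$ is positive, even and integrable, and $|t^mG^{(m)}(t)|\le C_m(1+|t|)^mG(t)$. Expand $(1-2\theta_1e^{-|t|}+e^{-2|t|})^{-\mu}$ and note that the odd powers of $\theta_1$ have zero mean. We obtain, for some $c_*>0$,
\begin{equation}\label{expG}
G(t)=c_*e^{-\mu|t|}+G_1(t),\qquad |G_1|+|G_1'|=O(e^{-(\mu+2)|t|})\ \hbox{ as }|t|\to\infty .
\end{equation}
Write $\hat G(\xi)=1/\Theta(i\xi)$. This is a symbol of order $-2\gamma$. By \eqref{theta}, it is a completely monotone function of $\xi^2$, and $\hat G'(\xi)<0$ for $\xi>0$. In particular, $G$ is a positive mixture of heat kernels.

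The next lemma is essentially known (cf.\ \cite{clo2,li,aghw}). We include a proof.

\begin{lemma}\label{reduction}
{\rm(a)} If $\gamma=k\in\mathbb N$, every classical solution of \eqref{pde} satisfies \eqref{int}.

{\rm(b)} Every singular solution is radial and non-increasing in $|x|$.
\end{lemma}

\begin{proof}
(a) Test \eqref{pde} with a high power of a cut-off function of an annulus and apply H\"older's inequality. For all $R>0$, this gives
$$\int_{R<|x|<2R}u^p\le CR^\mu,\qquad \int_{R<|x|<2R}u\le CR^{n-\mu}.$$
By a dyadic summation, $I(u^p)$ also satisfies the second bound. Hence $u-I(u^p)$ is polyharmonic in $\R^n\setminus\{0\}$, and it is $O(|x|^{-\mu})$ by interior estimates. Each of its spherical harmonic coefficients is a combination of powers $r^\lambda$ with $\lambda\ge0$ or $\lambda\le-2\mu$. So they all vanish.

(b) Let $0<\lambda<|x_0|$ and $B=B_\lambda(x_0)$, and let $u_\lambda$ be the Kelvin transform of $u$ in $\partial B$. In $B$ we have
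$$u-u_\lambda=\int_Bk(\cdot,z)(u^p-u_\lambda^p)(z)\,dz,\qquad 0<k(y,z)\le C|y-z|^{-2\mu}.$$
With $E_\lambda=B\cap\{u>u_\lambda\}$, the Hardy--Littlewood--Sobolev inequality gives
$$\|u-u_\lambda\|_{L^{p+1}(E_\lambda)}\le C\|u\|^{p-1}_{L^{p+1}(E_\lambda)}\|u-u_\lambda\|_{L^{p+1}(E_\lambda)}.$$
Thus $E_\lambda$ is empty whenever its measure is small, and in particular for small $\lambda$.

Suppose $E_{\lambda_0}$ is empty for some $\lambda_0<|x_0|$. Since $u_{\lambda_0}$ is unbounded in $B_{\lambda_0}(x_0)$ and $u$ is not, the identity above gives $u<u_{\lambda_0}$ there. So $|E_\lambda|\to0$ as $\lambda\to\lambda_0$. It follows that $E_\lambda$ is empty for all $\lambda<|x_0|$.

Letting the spheres tend to hyperplanes, we find that $u(y)\le u(y')$ whenever the bisector of $y$ and $y'$ separates $y$ from $0$. This happens exactly when $|y|>|y'|$.
\end{proof}

Let $\cA$ be the set of continuous solutions $v\ge0$ of \eqref{cyl}, with the topology of locally uniform convergence. If $v\in\cA\setminus\{0\}$, then $v>0$, and both $v(t)$ and $v(-t)$ give radial solutions of \eqref{int}. These are singular solutions or centered bubbles, hence non-increasing. Therefore
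\begin{equation}\label{grad}
|v'|\le\mu v .
\end{equation}
Then $v(t)\ge v(t)^p\int G(s)e^{-p\mu|s|}ds$, so $v\le C$. Thus $\cA$ is compact. Its elements are $C^1$, and the periodic ones are smooth by bootstrapping.

Write $\cB[f,g](t)=\int_0^\infty G'(\tau)\int_{t-\tau}^tf(x)g(x+\tau)\,dx\,d\tau$. Differentiating in $t$ and integrating by parts in $\tau$, we get
\begin{equation}\label{Bder}
\big(\cB[f,g]+\cB[g,f]\big)'=-f\,(G*g)'-g\,(G*f)' .
\end{equation}
In particular,
\begin{equation}\label{Hder}
\frac{d}{dt}H_t[v]=v^p\,(v-G*v^p)'.
\end{equation}
So $H$ is a continuous, translation invariant function on $\cA$.

A \emph{Jacobi field} of $v\in\cA$ is a continuous function $w$ of polynomial growth with $w=G*(Vw)$, where $V=pv^{p-1}$. With $f=v^p$, the linearization of $H$ is
$$dH(w)=fw+\cB[f,Vw]+\cB[Vw,f].$$
It does not depend on $t$. The function $v'$ is a Jacobi field, and $dH(v')=0$. We call a non-constant periodic $v\in\cA$ \emph{regular} if every Jacobi field with $dH(w)=0$ is a multiple of $v'$.

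\begin{lemma}\label{ift}
A regular $v$ of period $T$ lies in a $C^1$ family of $T(h)$-periodic solutions $v^h$ with $H(v^h)=h$, defined for $h$ near $H(v)$. If $v$ is even, so is $v^h$.
\end{lemma}

\begin{proof}
Rescale the period to $1$. Put $G^S(t)=SG(St)$, and let $\phi_0\in C^2(\R/\mathbb Z)$ correspond to $v$. Let $\bar H(\phi,S)$ be the mean of $H_t[\phi(\cdot/S)]$ over a period. We solve for $(\phi,S,\lambda)$ the system
$$\phi-G^S*\phi^p=\lambda\phi_0',\qquad\int_0^1(\phi-\phi_0)\phi_0'=0,\qquad \bar H(\phi,S)=h .$$
It is of class $C^1$, and its linearization at $(\phi_0,T,0)$ is Fredholm of index zero.

For all $\phi$ and $S$ we have $\int_0^1(\phi-G^S*\phi^p)(\phi^p)'=0$. Hence $\lambda=0$ for nearby solutions, and $\dot\lambda=0$ for any $(\dot\phi,\dot S,\dot\lambda)$ in the kernel of the linearization. For such an element,
$$w(t)=\dot\phi(t/T)-(\dot S/T)\,t\,v'(t)$$
is a Jacobi field with $dH(w)=0$. By regularity, $\dot S=0$ and $\dot\phi\in\R\phi_0'$. The second equation then gives $\dot\phi=0$. So the implicit function theorem applies, and evenness follows from its uniqueness statement.
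\end{proof}

\begin{proposition}\label{key}
Suppose that $\gamma\in\mathbb N$ or $\gamma\le3$.
\begin{enumerate}
\item[(i)] Every $v\in\cA$ is periodic or has a limit as $t\to+\infty$.
\item[(ii)] Every non-constant periodic $v\in\cA$ is regular.
\item[(iii)] For such $v$, every element of $\cA$ close enough to $v$ is a translate of some $v^h$.
\item[(iv)] There is a compactly supported probability measure $\zeta$ with $\hat\zeta(\omega_0)\ne0$ such that the map
$$\pi(v)=\big(\zeta*v(0),\ \zeta*v'(0)\big)$$
is injective on a neighborhood of $a_0$ in $\cA$.
\end{enumerate}
\end{proposition}

\section{$\gamma=k$ is an integer}\label{sec3}

Write $L=\sum_{j=0}^k(-1)^jc_j\partial_t^{2j}$, with $c_k=1$, and set
$$\Omega(y,z)=\sum_{j=1}^k(-1)^jc_j\sum_{i=0}^{2j-1}(-1)^iy^{(i)}z^{(2j-1-i)} .$$
This is a non-degenerate skew form on the $2k$-dimensional space of jets, and $\Omega(y,z)'=yLz-zLy$.

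\begin{lemma}\label{simple}
Let $V\ge0$ be bounded and uniformly continuous on $\R$. If $w\not\equiv0$ solves $Lw=Vw$ and has polynomial growth, then all zeros of $w$ are simple.
\end{lemma}

\begin{proof}
This is clear for $k=1$, so let $k\ge2$. The characteristic roots of \eqref{fact} are real and simple. Hence, for small $\epsilon>0$,
$$L+\epsilon=(-1)^k\prod_{i=0}^{2k-1}(\partial_t-\lambda_i)\qquad\hbox{with }\lambda_i\in\R .$$
Put $x_0=w$ and $x_{i+1}=(\partial_t-\lambda_i)x_i$ for $0\le i\le2k-2$. Extend the indices by $x_{i+2k}=(-1)^kx_i$. Then
\begin{equation}\label{chain}
x_i'=\lambda_ix_i+q_ix_{i+1},\qquad q_0=\dots=q_{2k-2}=1,\quad q_{2k-1}=V+\epsilon>0 .
\end{equation}
By interpolation, the vector $x=(x_0,\dots,x_{2k-1})$ has polynomial growth.

\emph{Step 1. Counting sign changes.} If $x\in\R^{2k}$ has no zero entry, let $N(x)$ be the number of $i\in\{0,\dots,2k-1\}$ with $x_ix_{i+1}<0$. Then $N(x)\equiv k\pmod 2$. For any $x\neq0$, let $N_-(x)$ and $N_+(x)$ be the least and greatest values of $N$ arbitrarily close to $x$. If two consecutive entries vanish, then $N_+\ge N_-+2$.

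Suppose a solution of \eqref{chain} satisfies $x_i(t_0)=\dots=x_{m-1}(t_0)=0\ne x_m(t_0)$. Then $x_i(t)\sim c\,x_m(t_0)(t-t_0)^{m-i}$ with $c>0$. So a block of zeros takes the sign of the next entry just after $t_0$, and it alternates just before $t_0$. Thus $N(x(t))$ equals $N_+(x(t_0))$ just before $t_0$ and $N_-(x(t_0))$ just after. Consequently, every nonzero solution satisfies
\begin{equation}\label{mono}
N_+(x(t))\le N_-(x(s))\qquad\hbox{for }s<t .
\end{equation}

Define the closed symmetric cones
$$K=\{0\}\cup\{N_-\le k-2\},\qquad K'=\{0\}\cup\{N_+\ge k\}.$$
By \eqref{mono}, the forward flow maps $K\setminus\{0\}$ into the interior of $K$. The backward flow preserves $K'$ and maps $K'\setminus\{0\}$ into the complement of $K$. The translates of $V$ are precompact in $C[0,1]$, and each limit gives a system of the form \eqref{chain}. So there is $\delta>0$ such that, for all solutions $y,z$ and all $t$,
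\begin{align}
z(t)\in K&\ \Longrightarrow\ \overline B\big(z(t+1),\delta|z(t+1)|\big)\subset K,\label{in}\\
y(t+1)\in K'&\ \Longrightarrow\ {\rm dist}(y(t),K)\ge\delta|y(t)| .\label{out}
\end{align}

\emph{Step 2. We claim that $x(t)\notin K$ for all $t$.} Suppose instead that, say, $x(0)\in K$.

The $(k+1)$-dimensional subspace $\{x_0=\dots=x_{k-2}=0\}$ lies in $K'$. Indeed, $N_+\ge k-1$ on it, and hence $N_+\ge k$ by parity. Flow this subspace backward from time $T$, and let $T\to\infty$ along a subsequence. We obtain a $(k+1)$-dimensional space $Y$ of solutions with $y(t)\in K'$ for all $t$.

Fix $y\in Y\setminus\{0\}$. For $m\in\mathbb N$, let
$$s_m=\max\{s\ge0:\ x(m)+s\,y(m)\in K\}.$$
By \eqref{out}, $s_m|y(m)|\le|x(m)|/\delta$. By \eqref{in}, $s_1>0$. Put $z=x+s_my$. Since $-x(m+1)\in K$, \eqref{out} gives $|z(m+1)|\ge\delta s_m|y(m+1)|$. Now \eqref{in} yields $s_{m+1}\ge(1+\delta^2)s_m$. Hence
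$$|y(m)|\le C(1+\delta^2)^{-m}|x(m)|\to0 .$$
Since $\Omega$ is conserved, it vanishes identically on $Y$. This is impossible, because $\Omega$ is non-degenerate and $\dim Y>k$.

\emph{Step 3. Conclusion.} By Step 2, $N_-(x(t))\ge k$. Apply the same argument to $w(-t)$, with the roots $-\lambda_i$. The corresponding vector has entries $(-1)^ix_i(-t)$, so we get $2k-N_+(x(t))\ge k$. Thus $N_+=N_-=k$ for all $t$, and $x_0$, $x_1$ never vanish together.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $\gamma=k$]
Lemma \ref{simple} applies to the difference of two elements of $\cA$. So $v\in\cA$ is determined by $(v(0),v'(0))$, which gives (iv) with $\zeta$ the Dirac mass.

In particular, $v$ is symmetric about each of its critical points. If it has two, it is periodic. Otherwise it is eventually monotone. This proves (i).

For (ii), Lemma \ref{simple} shows that the space of Jacobi fields of $v$ has dimension at most two. It contains the generalized eigenspace of the monodromy of $L-V$ for the eigenvalue $1$. This eigenspace contains $v'$, and $\Omega$ is non-degenerate on it, because the monodromy preserves $\Omega$. Hence the Jacobi fields form a plane on which $\Omega$ is non-degenerate.

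For $w\in C_c^\infty$, \eqref{Bder} shows that $fw+\cB[f,Lw]+\cB[Lw,f]$ has derivative $wLv'-v'Lw$. It therefore equals $\Omega(w,v')$. By a cut-off argument, the same identity holds for Jacobi fields. So $dH(w)=\Omega(w,v')$, and (ii) follows.

For (iii), we may assume that $v$ attains its minimum at $0$. Then $v''(0)>0$, by Lemma \ref{simple} applied to $v'$. Translate $v^h$ so that it has a local minimum at $0$. The function $w=\partial_hv^h$ is a Jacobi field with $dH(w)=1$ and $w'(0)=0$. Hence $w(0)\ne0$, and the values $v^h(0)$ cover a neighborhood of $v(0)$. A solution close to $v$ has a local minimum with value in this neighborhood. By the injectivity above, it is a translate of some $v^h$.
\end{proof}

\section{$0<\gamma\le3$}\label{sec4}

Put $\kappa=\mu+\min\{\gamma,1\}$. The strip $|{\rm Re}\,z|\le\kappa$ contains no pole of $\Theta$ and exactly two zeros, $\pm\mu$. We first state the frequency inequality, which is proved in Appendix \ref{app}.

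\begin{lemma}\label{phase}
There exist $b\ge\gamma$ and $\delta>0$ such that
$${\rm Re}\big[(b-i\xi)\,\Theta(\kappa+i\xi)\big]\le-\delta\qquad\hbox{for all }\xi\in\R .$$
\end{lemma}

Let $X_\pm=e^{\pm\kappa t}L^2(\R)$ and $X=e^{\kappa|t|}L^2(\R)$. The dual of $X$ is $X_+\cap X_-$. Put
$$G_\pm=G-c_*e^{\pm\mu t}.$$
By \eqref{expG}, $e^{\mp\kappa t}G_\pm\in L^1$, so convolution with $G_\pm$ is bounded on $X_\pm$. The Laplace transform of $G_+$ on the line ${\rm Re}\,z=\kappa$ is $1/\Theta(z)$. Indeed, $c_*e^{-\mu|t|}$ and $c_*(e^{-\mu|t|}-e^{\mu t})$ both have transform $2c_*\mu/(\mu^2-z^2)$, each in its own region of convergence.

For a fixed large constant $C_0$, let
$$\mathcal V=\{V\hbox{ Lipschitz}:\ 0\le V\le C_0,\ |V'|\le2\gamma V\}.$$
We have $(p-1)\mu=2\gamma$. So by \eqref{grad}, $\mathcal V$ contains the potential
$$V=p\int_0^1\big(sv+(1-s)\tilde v\big)^{p-1}ds\qquad\hbox{for all }v,\tilde v\in\cA.$$
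This potential satisfies $\tilde v^p-v^p=V(\tilde v-v)$.

\begin{lemma}\label{inv}
The operators $w\mapsto w-G_\pm*(Vw)$ are invertible on $X_\pm$, uniformly in $V\in\mathcal V$.
\end{lemma}

\begin{proof}
By reflection, it suffices to treat $X_+$. Put $w=e^{\kappa t}W$. The operator becomes $1-P^{-1}V$ on $L^2$, where $P$ is the Fourier multiplier with symbol $\Theta(\kappa+i\xi)$. The modulus of this symbol is comparable to $(1+|\xi|)^{2\gamma}$.

For $W\in H^{1+2\gamma}$, Lemma \ref{phase} and an integration by parts give
\begin{equation}\label{pop}
\int(PW-VW)(W'+bW)\le-\delta\|W\|_2^2-\int\Big(bV-\frac{V'}2\Big)W^2\le-\delta\|W\|_2^2 .
\end{equation}
Hence $\|W\|_2\le C\|PW-VW\|_{H^1}$.

Now let $W-P^{-1}VW=F$ in $L^2$. Multiplication by $V$ is bounded on $H^s$ for $0\le s\le1$. So for some fixed $m$, the operator $(P^{-1}V)^m$ maps $L^2$ boundedly into $H^{1+2\gamma}$. Applying the last estimate to $W_m=(P^{-1}V)^mW$ gives $\|W_m\|_2\le C\|F\|_2$. Since $W=W_m+\sum_{i<m}(P^{-1}V)^iF$, we get $\|W\|_2\le C\|F\|_2$. Invertibility follows by the method of continuity along $sV$, $0\le s\le1$.
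\end{proof}

Let $\chi=1_{\{t>0\}}$ and $E={\rm span}\{e^{\mu t},e^{-\mu t}\}\subset X$. Define
$$\mathcal Gg=G_+*(\chi g)+G_-*((1-\chi)g),\qquad Z_V=\{w\in X:\ w-\mathcal G(Vw)\in E\}.$$
The operator $\mathcal G$ is bounded on $X$. The space $Z_V$ contains every solution of $w=G*(Vw)$ of polynomial growth.

\begin{lemma}\label{dim}
For $V\in\mathcal V$ we have $\dim Z_V=2$. Suppose that $V_j\to V$ locally uniformly in $\mathcal V$, and that $w_j\in Z_{V_j}$ is bounded in $X$. Then a subsequence of $w_j$ converges in $X$ to an element of $Z_V$.
\end{lemma}

\begin{proof}
Let $w-\mathcal G(Vw)=r$. Then
\begin{align*}
\chi w-G_+*(V\chi w)&=\chi r+\mathcal C(Vw),\\
(1-\chi)w-G_-*(V(1-\chi)w)&=(1-\chi)r-\mathcal C(Vw),
\end{align*}
where $\mathcal Cg=\chi\,G_1*((1-\chi)g)-(1-\chi)\,G_1*(\chi g)$.

After conjugation by the weights, $\mathcal C:X\to X_+\cap X_-$ consists of two Hankel operators with the integrable kernel $e^{\kappa|t|}G_1$. So it is compact. Lemma \ref{inv} gives
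\begin{equation}\label{est}
\|w\|_X\le C\|w-\mathcal G(Vw)\|_X+C\|\mathcal C(Vw)\|_{X_+\cap X_-}.
\end{equation}
For the second assertion, pass to a weak limit $w$ of $w_j$. It belongs to $Z_V$. Then apply \eqref{est}, with potential $V_j$, to $w_j-w$.

By \eqref{est}, the operator $1-s\mathcal GV$ is semi-Fredholm for $0\le s\le1$. Hence $1-\mathcal GV$ is Fredholm of index $0$, and the induced map $X\to X/E$ has index $2$. It remains to show that this map is onto.

Let $\varphi\in X_+\cap X_-$ annihilate $E$ and the range of $1-\mathcal GV$. The first condition gives $G_+*\varphi=G_-*\varphi=:z$, and $z\in X_+$. The second then reads $\varphi=Vz$. So $z=G_+*(Vz)$, and $z=0$ by Lemma \ref{inv}. Thus $\varphi=0$.
\end{proof}

A priori, the elements of $Z_V$ grow too fast for the integrals in $dH$ to converge. We extend $dH$ by means of \eqref{expG}. Let $g\in X$ and
$$w=\mathcal Gg+c_*\big(A(0)e^{-\mu t}+B(0)e^{\mu t}\big).$$
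With these initial values, solve $A'=-\mu A+g$ and $B'=\mu B-g$. Then $w=c_*(A+B)+G_1*g$.

Now fix $v\in\cA$, and put $f=v^p$ and
$$A_f(t)=\int_{-\infty}^te^{-\mu(t-s)}f(s)\,ds,\qquad B_f(t)=\int_t^\infty e^{-\mu(s-t)}f(s)\,ds .$$
Let $\cB_1$ be defined like $\cB$, with $G_1$ in place of $G$. Then $\cB[f,f]=-c_*\mu A_fB_f+\cB_1[f,f]$. Set
$$D(w,g)=fw-c_*\mu(A_fB+B_fA)+\cB_1[f,g]+\cB_1[g,f].$$
By \eqref{expG}, this is a continuous linear map from the data $(g,A(0),B(0))\in X\times\R^2$ to $L^2_{\rm loc}$. For $g\in C_c^\infty$, the equations for $A,B,A_f,B_f$ and the analogue of \eqref{Bder} for $G_1$ give
\begin{equation}\label{Dder}
D(w,g)'=f'w-g\,v' .
\end{equation}
By density, this holds in the sense of distributions for all $g\in X$.

For $V=pv^{p-1}$ and $w\in Z_V$, it follows that $D(w,Vw)$ is constant. This constant equals $dH(w)$ when $w$ is a Jacobi field, and we keep this notation on all of $Z_V$.

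\begin{lemma}\label{nondeg}
If $v\in\cA$ is not constant and $V=pv^{p-1}$, then the kernel of $dH$ in $Z_V$ is $\R v'$.
\end{lemma}

\begin{proof}
By Lemma \ref{dim}, it suffices to show that $dH\not\equiv0$ on $Z_V$. Choose $\varphi\in C_c^\infty$ with $\int\varphi v'\ne0$. By Lemma \ref{inv}, there exist $w_\pm\in X_\pm$ with
$$w_\pm=G_\pm*g_\pm,\qquad g_\pm=Vw_\pm+\varphi .$$
We have $w_\pm-\mathcal Gg_\pm\in E$, so $w_+-w_-\in Z_V$.

The functions $A,B$ associated with $w_+$ are $\int_{-\infty}^te^{-\mu(t-s)}g_+\,ds$ and $-\int_{-\infty}^te^{\mu(t-s)}g_+\,ds$. They belong to $X_+$, and hence so does $D(w_+,g_+)$. By \eqref{Dder}, the derivative of $D(w_+,g_+)$ is $-\varphi v'$. Therefore
$$D(w_+,g_+)=-\int_{-\infty}^t\varphi v',\qquad\hbox{and likewise}\qquad D(w_-,g_-)=\int_t^\infty\varphi v'.$$
Thus $dH(w_+-w_-)=-\int\varphi v'\ne0$.
\end{proof}

\begin{lemma}\label{locuniq}
Suppose that $v_j,\tilde v_j\to v$ in $\cA$, that $v$ is not constant, and that $H(v_j)=H(\tilde v_j)$. Then $v_j=\tilde v_j(\cdot+s_j)$ for all large $j$, with $s_j\to0$.
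\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty$ with $\int\varphi v'\ne0$. After translating $\tilde v_j$ by some $s_j\to0$, we may assume that $\int\varphi(\tilde v_j-v_j)=0$.

Suppose that $\tilde v_j\ne v_j$ along a subsequence, and put $w_j=(\tilde v_j-v_j)/\|\tilde v_j-v_j\|_X$. By Lemma \ref{dim}, a further subsequence converges in $X$ to some $w\in Z_V\setminus\{0\}$, and $\int\varphi w=0$. The corresponding data $(g,A(0),B(0))$ converge as well.

Write $f=v_j^p$ and $\tilde f=\tilde v_j^p$. Then
\begin{align*}
0=H(\tilde v_j)-H(v_j)={}&\frac{\tilde v_j^{p+1}-v_j^{p+1}}{p+1}-c_*\mu\big(A_fB_{\tilde f-f}+B_{\tilde f}A_{\tilde f-f}\big)\\
&+\cB_1[f,\tilde f-f]+\cB_1[\tilde f-f,\tilde f].
\end{align*}
Divide by $\|\tilde v_j-v_j\|_X$ and pass to the limit in $L^1(0,1)$. We get $dH(w)=0$. By Lemma \ref{nondeg}, $w$ is a nonzero multiple of $v'$. This contradicts $\int\varphi w=0$.
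\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $\gamma\le3$]
Assertion (ii) is contained in Lemma \ref{nondeg}. Assertion (iii) follows from Lemma \ref{locuniq}, applied to a sequence $v_j\to v$ and to $\tilde v_j=v^{H(v_j)}$.

For (i), suppose that $v(\cdot+t_j)$ converges to a non-constant $\bar v$ for some $t_j\to\infty$. Since $H(\bar v)=H(v)$, Lemma \ref{locuniq} gives $v(\cdot+t_j+s_j)=\bar v$ for all large $j$. So $v$ is periodic. Otherwise every such limit is $0$ or $a_0$. Since $H$ distinguishes these two constants, $v$ converges.

For (iv), take $\zeta$ smooth, with $\hat\zeta(\omega_0)\ne0$. For the constant potential $V=pa_0^{p-1}$, Lemma \ref{dim} gives $Z_V={\rm span}\{\cos\omega_0t,\sin\omega_0t\}$. The linear map $\pi$ is injective on this space. If there were $v_j\ne\tilde v_j$ tending to $a_0$ with $\pi(v_j)=\pi(\tilde v_j)$, their normalized differences would subconverge to a nonzero $w\in Z_V$ with $\pi(w)=0$. This is impossible.
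\end{proof}

\section{Classification and isolated singularities}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduction}, it suffices to describe $\cA$.

\emph{Step 1. Small periodic solutions.} Since $\hat G'(\omega_0)\ne0$, the Crandall--Rabinowitz theorem \cite{cr} applies in the space of even periodic functions, with the period as parameter. It gives a continuous branch of even periodic solutions
\begin{equation}\label{small}
a_0+\epsilon\cos(2\pi t/T^\epsilon)+o(\epsilon)\ \hbox{ in }C^2,\qquad T^\epsilon\to2\pi/\omega_0\ \hbox{ as }\epsilon\to0 .
\end{equation}
The images of their orbits under $\pi$ are small closed curves winding around $(a_0,0)$.

\emph{Step 2. Non-periodic solutions are bubbles.} Let $v\in\cA$ be non-periodic. By Proposition \ref{key}(i), it tends to $a_0$ or to $0$ as $t\to+\infty$.

In the first case, Proposition \ref{key}(iv) shows that the path $\pi(v(\cdot+t))$ avoids $(a_0,0)$ for large $t$. Since it converges to this point, it meets one of the small curves of Step 1. By (iv) again, $v$ is periodic, a contradiction.

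So $v\to0$. Choose $\mu'\in(\mu/p,\mu)$. Then $0<\Theta(\mu')<\Theta(0)$. Since $v^{p-1}\le\frac12\Theta(\mu')$ for large $t$, we have
$$v\le Ce^{-\mu't}+\tfrac12\Theta(\mu')\,G*v\qquad\hbox{on }\R .$$
Iterating this inequality gives $v\le Ce^{-\mu't}$. As $p\mu'>\mu$, \eqref{cyl} improves the bound to $v\le Ce^{-\mu t}$. The corresponding function $u$ is bounded near the origin, so it is a bubble. In particular, $H(v)=0$.

\emph{Step 3. The range of $H$.} By Proposition \ref{key}(ii) and Lemma \ref{ift}, no non-constant periodic solution is a maximum or minimum point of $H$ on the compact set $\cA$. All other elements have $H\in\{h_0,0\}$. Therefore, writing $\cA_h=\cA\cap\{H=h\}$:
\begin{itemize}
\item $H$ takes its values in $[h_0,0]$;
\item $\cA_{h_0}=\{a_0\}$, and $\cA_0$ consists of $0$ and the bubbles;
\item for $h_0<h<0$, $\cA_h$ consists of non-constant periodic solutions.
\end{itemize}

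\emph{Step 4. Uniqueness.} By compactness and Proposition \ref{key}(iii), the number of orbits in $\cA_h$ is finite and locally constant on $(h_0,0)$. By Step 1 it is positive. So these orbits form $m\ge1$ continuous families over $(h_0,0)$. By compactness, each family tends uniformly to $a_0$ as $h\to h_0$.

The mean $\bar v$ of a non-constant periodic solution satisfies $\Theta(0)\bar v=\overline{v^p}>\bar v^{\,p}$. Hence $\min\zeta*v\le\bar v<a_0$. Along each family, $\min\zeta*v$ is continuous and tends to $a_0$ as $h\to h_0$. So any two families have members arbitrarily close to $a_0$ with the same value of $\min\zeta*v$. Translate these members so that the minimum is attained at $0$. They then coincide, by Proposition \ref{key}(iv). Hence $m=1$.

\emph{Step 5. Shape and period.} Apply Lemma \ref{ift} with the minimal period. The nearby periods $T(h)$ are again minimal, since otherwise the limit would be constant or have a smaller period. So $T_h$ is $C^1$. Starting from \eqref{small}, we may choose $v_h$ even and continuous in $h$, and $T_h\to2\pi/\omega_0$ as $h\to h_0$.

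Let $G_T$ be the $T$-periodization of $G$, where $T=T_h$. It is a mixture of heat kernels of the circle, so it is strictly decreasing on $(0,T/2)$. On odd $T$-periodic functions, the operator $w\mapsto G*(Vw)$ therefore has the positive kernel
$$\big(G_T(t-s)-G_T(t+s)\big)V(s),\qquad t,s\in(0,T/2).$$
This operator is compact and self-adjoint in $L^2(V\,dt)$. Its largest eigenvalue is simple, and it is the only one with an eigenfunction of one sign.

Now $1$ is always an eigenvalue, with eigenfunction $v_h'$. Hence the set of $h$ for which $1$ is the largest eigenvalue is open and closed. It is non-empty by \eqref{small}. Thus $v_h'$ does not vanish on $(0,T_h/2)$, which proves (a).

By \eqref{cyl}, $\max v_h\ge a_0$. So as $h\to0$, the solutions $v_h$, centered at a maximum, subconverge to a bubble. Hence $T_h\to\infty$ and $\min v_h\to0$. This proves (b).

For integer $\gamma$, the continuous map $h\mapsto\min v_h$ is injective by Lemma \ref{simple}. This gives (c).
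\end{proof}

The next proof follows a compactness scheme familiar from \cite{kmps}.

\begin{proof}[Proof of Theorem \ref{local}]
Put $v(t)=e^{-\mu t}\bar u(e^{-t})$ for $t\ge1$, and extend $v$ by a constant. Then $v$ lies between two positive constants. By the hypotheses,
$$\varrho:=v-G*v^p=O(e^{-\sigma t})\qquad\hbox{for some }\sigma\in(0,\mu).$$
Replacing $v$ by $G*v^p$ changes it by $O(e^{-\sigma t})$, preserves these properties, and improves its H\"older regularity. After finitely many such steps, $v$ is bounded in $C^2$. Decreasing $\sigma$, we get $\varrho'=O(e^{-\sigma t})$ by interpolation. Then \eqref{Hder} gives
$$H_t[v]=h+O(e^{-\sigma t})\qquad\hbox{for some }h.$$

Every limit of translates of $v$ at $+\infty$ belongs to $\cA_h$ and has a positive lower bound. By Theorem \ref{main}, $h\in[h_0,0)$ and the limit is a translate of $v_h$. Let $\|w\|=\sup e^{-|t|}|w(t)|$, and put
$$d(t)=\min_s\|v(\cdot+t)-v_h(\cdot+s)\| ,$$
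the minimum being attained at $s(t)$. Then $d(t)\to0$. If $h>h_0$, the triangle inequality gives
\begin{equation}\label{drift}
{\rm dist}\big(s(t+\tau)-s(t)-\tau,\ T_h\mathbb Z\big)\le C\big(d(t)+d(t+\tau)\big),\qquad0\le\tau\le1 .
\end{equation}
So \eqref{asym} follows once we know that $d$ decays exponentially.

Suppose it does not. For each $j$, choose $t$ with $d(t)e^{t/j}$ very large, and let $t_j$ maximize $d(s)e^{-|s-t|/j}$ over $s\ge0$. We obtain $t_j\to\infty$ such that $d_j=d(t_j)$ satisfies
$$d_j\ge e^{-t_j/j},\qquad d(s)\le d_j\,e^{|s-t_j|/j}\quad\hbox{for all }s\ge0 .$$
Put $w_j=\big(v(\cdot+t_j)-v_h(\cdot+s(t_j))\big)/d_j$. By these bounds and \eqref{drift},
$$|w_j(t)|\le C(1+|t|)\,e^{|t|/j}\qquad\hbox{on }\R.$$
Moreover, $w_j=G*(V_jw_j)+\varrho(\cdot+t_j)/d_j$ with $V_j$ bounded, and the last term tends to zero locally uniformly.

Hence a subsequence of $w_j$ converges in $\|\cdot\|$ to a Jacobi field $w$ of a translate of $v_h$, which we rename $v_h$. The minimality of $s(t_j)$ gives $\|w-\lambda v_h'\|\ge1$ for all $\lambda\in\R$.

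\emph{Case 1: $h>h_0$.} Here
$$dH(w)=\lim_{j\to\infty}\frac{H_{t_j}[v]-h}{d_j}=0 .$$
This contradicts Proposition \ref{key}(ii).

\emph{Case 2: $h=h_0$.} Here the $w_j$ are bounded by $Ce^{|t|/j}$, so $w$ is bounded. Its Fourier transform is supported in $\{\pm\omega_0\}$. Thus $w=M\cos(\omega_0t+\phi)$ with $M\ne0$.

Put $g=v^p-a_0^p$. Since $\cB[1,g]+\cB[g,1]=-G*g$, we have
$$H_t[v]-h_0=\int_{a_0}^{v(t)}(s^p-a_0^p)\,ds+\cB[g,g](t)+a_0^p\,\varrho(t).$$
Evaluate this at $t_j+t$, divide by $d_j^2$, and let $j\to\infty$. With $V_0=pa_0^{p-1}$, we obtain
$$\tfrac12V_0w^2+V_0^2\,\cB[w,w]\equiv0 .$$
But $V_0\hat G(\omega_0)=1$, so the mean of the left side over a period is
$$\frac{M^2V_0}4+\frac{M^2V_0^2}2\int_0^\infty\tau G'(\tau)\cos\omega_0\tau\,d\tau=-\frac{M^2V_0^2}{4}\,\omega_0\hat G'(\omega_0)>0 .$$
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
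The estimates \eqref{known} hold at a non-removable singularity by Jin--Xiong \cite{jx} in case (a), and by Caffarelli--Jin--Sire--Xiong \cite{cjsx} in case (b). The function $u-I(1_{B_{1/2}}u^p)$ is $\gamma$-harmonic in $B_{1/2}\setminus\{0\}$ and is $O(|x|^{-\mu})$. Since $\mu<n-2\gamma$, its singularity is removable, so it is bounded near $0$. Now Theorem \ref{local} applies.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma \ref{phase}}\label{app}

By conjugation symmetry, we may take $\xi\ge0$. At $\xi=0$, exactly one factor of \eqref{theta} is negative, so $\Theta(\kappa)<0$.

Let $\xi>0$ and $z=\kappa+i\xi$, and write $a(x)=\arctan(x/\xi)$. For $x>0$, put
$$\vartheta(x)=-\arg(x^2-z^2)=a(x+\kappa)-a(x-\kappa)\in(0,\pi).$$
This is a decreasing function of $x$. By \eqref{theta}, $\Theta(z)=|\Theta(z)|e^{-i\phi}$, where
$$\phi=\sum_{j\ge0}\big(\vartheta(\mu+2j)-\vartheta(\mu+2\gamma+2j)\big).$$
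For fixed $\mu$ and $\kappa$, the sum increases with $\gamma$. For integer $\gamma$, it telescopes. Moreover,
\begin{equation}\label{sine}
{\rm Re}\big[(b-i\xi)\Theta(z)\big]=-|b-i\xi|\,|\Theta(z)|\,\sin\big(\phi-a(b)\big).
\end{equation}

\emph{Case 1: $0<\gamma\le1$.} Here $\kappa=n/2$, and we take $b=\gamma$. The function $S(x)=a(x+\gamma)-a(x-\gamma)$ is decreasing for $x\ge0$. Since $n\ge2$,
$$\phi=\sum_{j\ge0}\big(S(2j)-S(n+2j)\big)\ge S(0)=2a(\gamma).$$
On the other hand, $\phi\le\vartheta(\mu)$. Hence
$$a(\gamma)\le\phi-a(b)\le\vartheta(\mu)<\pi .$$

In the remaining cases $\kappa=\mu+1$, and
\begin{align*}
\vartheta(\mu)&=a(2\mu+1)+a(1),\\
\vartheta(\mu+2)&=a(2\mu+3)-a(1),\\
\vartheta(\mu+4)&=a(2\mu+5)-a(3).
\end{align*}

\emph{Case 2: $1\le\gamma\le2$.} Take $b=2$. We have $\vartheta(\mu)\le\phi\le\vartheta(\mu)+\vartheta(\mu+2)$ and $a(2)\le2a(1)$. Hence
$$0<a(2\mu+1)-a(1)\le\phi-a(b)\le a(2\mu+1)+a(2\mu+3)<\pi .$$

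\emph{Case 3: $2\le\gamma\le3$.} Take $b=2\mu+3$. Comparing with the orders $2$ and $3$ gives
$$a(2\mu+1)\le\phi-a(b)\le a(2\mu+1)+a(2\mu+5)-a(3)<\pi .$$

In every case $b\ge\gamma$, and the left side of \eqref{sine} is continuous and negative on $[0,\infty)$. As $\xi\to\infty$, the angle $\phi-a(b)$ tends to zero and is at least $c/\xi$ for some $c>0$. Also $|\Theta(z)|\to\infty$. So \eqref{sine} tends to $-\infty$, and the lemma follows. \qed

\end{document}
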